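\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\bas}{\mathrm{bas}}
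\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Canonical integral models of Shimura varieties with parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Shimura variety has a canonical integral model at every prime and every parahoric level, as conjectured by Pappas and Rapoport. The proof does not use abelian varieties and includes the exceptional types. The models are quasi-projective. They are built from an integral structure on the canonical bundle, which is supplied by Ansch\"utz's extension theorem for parahoric torsors on the punctured spectrum of $\Ainf$.
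\end{abstract}

\maketitle

\section{Introduction}

Let $(G,X)$ be a Shimura datum, let $E$ be the completion of its reflex field at a place above a prime $p$, and let $k$ be the residue field of $\breve E$. As in \cite{PR} we assume that the center of $G$ has the same split rank over $\Q$ and over $\mathbb{R}$. Let $\cG$ be a parahoric model of $G_{\Q_p}$ over $\Z_p$, and consider the Shimura varieties $\Sh_K$ over $E$ of level
\[
K=\cG(\Z_p)K^p .
\]
They carry $\cG$-shtukas $\cP_K$ which are bounded by the Hodge cocharacter $\mu$, cf.\ \cite[\S 4.1]{PR}. We write $\cM^{\mathrm{int}}_{\cG,b,\mu}$ for the integral local Shimura varieties of \cite{SW}. Our main result is the following.

\begin{theorem}[cf.\ Theorem \ref{main}]\label{intro-main}
For $K^p$ sufficiently small there are normal, flat, quasi-projective $\cO_E$-schemes $S_K$ with generic fiber $\Sh_K$, to which the prime-to-$p$ Hecke maps extend as finite \'etale maps, and which have the following properties.
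\begin{enumerate}
\item[a)] For every discrete valuation ring $R$ of mixed characteristic over $\cO_E$,
\[
(\varprojlim\nolimits_{K^p}\Sh_K)(R[1/p])=(\varprojlim\nolimits_{K^p}S_K)(R).
\]
\item[b)] The shtuka $\cP_K$ extends to a $\cG$-shtuka on $S_K$, bounded by $\mu$.
\item[c)] Let $x\in S_K(k)$, and let $b_x$ be the Frobenius of the shtuka at $x$. The formal completion of $\cM^{\mathrm{int}}_{\cG,b_x,\mu}$ at its base point is isomorphic to $\Spd\widehat{\cO}_{S_K\otimes\cO_{\breve E},x}$, compatibly with the shtukas on both sides.
\end{enumerate}
\end{theorem}

This is \cite[Conjecture 4.2.2]{PR}, and Pappas and Rapoport have shown that these properties determine the $S_K$. There is no restriction on $p$, on the ramification of $G$, or on the type of $(G,X)$.

\begin{corollary}[cf.\ Corollary \ref{cor}]
If $\Sh_K$ is proper, then $S_K$ is projective. If $\cG$ is reductive, then $S_K$ is smooth.
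\end{corollary}

Let us recall what was known. For data of abelian type, integral models were constructed by Kisin \cite{Ki} and Kisin--Pappas \cite{KP}, and the conjecture was treated in \cite{PR}, \cite{DHKZ1} and \cite{DY}, see also \cite{MW}. These constructions start from a closure in a moduli space of abelian varieties. The $\cG$-structure on it is controlled by Ansch\"utz's theorem \cite{An} on extending torsors, or by its predecessors in \cite{Ki} and \cite{KP}. For general data, for example those of type $E_6$ or $E_7$, no such ambient space exists. Bakker, Shankar and Tsimerman \cite{BST} obtained canonical models at hyperspecial level for all sufficiently large $p$ by spreading out. Madapusi and Youcis \cite{MY} characterized such models $p$-adically, and treated data of pre-abelian type at odd hyperspecial primes. Takaya \cite{Ta} showed how to pass from a hyperspecial subgroup to the parahoric subgroups contained in it.

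In our proof Ansch\"utz's theorem provides the definition of the model. It attaches a $\cG$-torsor on $\Ainf$ to each geometric point of $\Sh_K$, and hence a norm to a power $\omega^c$ of the canonical bundle. We define $S_K$ as an open subscheme of
\[
\operatorname{Proj}\bigoplus_{m\geq 0}\{s\in H^0(\Sh^*_K,\omega^{cm})\mid |s|\leq 1\},
\]
where $\Sh^*_K$ is the minimal compactification. The difficulty is to prove that this ring is finitely generated, and to compute the completed local rings.

As a tool we first descend the Hodge--Tate period map to $\Bun_G$, that is, we construct an Igusa stack. After enlarging $G$ to a group $G'$, the non-basic locus of the flag variety has codimension at least two. Over the basic locus the descent then follows by covering the period domain with rational curves, cf.\ Section \ref{sec-basic}. It extends to all Newton strata by a Hartogs lemma, which rests on Bhatt's theorem on absolute integral closures, cf.\ Sections \ref{sec-hartogs} and \ref{sec-igusa}.

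The main part of the argument is the passage from this analytic object to a scheme. In Section \ref{sec-perfect} we show that the fibers of the Igusa stack over perfect rings are affine schemes, and we prove a valuative criterion for isomorphisms. It follows that the torsors given by Ansch\"utz's theorem at the individual points glue, and that their reductions live on the special fiber of some projective model, cf.\ Section \ref{sec-sp}. A slope estimate for Frobenius and the theorems of Keel and Witaszek then give finite generation, cf.\ Section \ref{sec-semiample}. We do not assume that $\cM^{\mathrm{int}}_{\cG,b,\mu}$ is representable, and we use no $p$-adic monodromy theorem. On the other hand, we do not compare the singularities of $S_K$ with those of the local model.

Several ideas are borrowed. Igusa stacks were conjectured by Scholze and constructed from integral models in \cite{Zh} and \cite{DHKZ2}; see also \cite{ShW} for recent work on uniformization. Their description by a groupoid action and the passage to Shimura subdata are due to Kim \cite{Kim}. Lemma \ref{approx} is a version of the fake Hasse invariants of \cite{Sch2}. Enlarging $G$ by a Weil restriction goes back to Piatetski-Shapiro, Borovoi and Milne, and is also used in \cite{MY}. Lemma \ref{factor} is modeled on the splitting models of Pappas and Rapoport. Our use of products of points follows Gleason \cite{Gl}, and our use of Keel's theorem follows Bhatt and Scholze \cite{BS1}.

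\section{Notations}

Let $C$ be a completed algebraic closure of $E$, and set $\Ainf=W(\cO_{C^\flat})$. The letter $\xi$ denotes a generator of the ideal defining an untilt. Unless stated otherwise, v-sheaves live on perfectoid spaces over $k$, and Shimura varieties are taken over $\breve E$. We identify rigid spaces with their diamonds, and write $S^\blacklozenge$ for the v-sheaf of the $p$-adic completion of a scheme $S$. We use \cite{Sch3}, \cite{SW} and \cite{FS} freely, and we write $\mu$ for whichever of $\mu^{\pm1}$ the context requires.

We fix a prime $\ell\neq p$. The group $K^p$ is always so small that its image in $G(\Q_\ell)$ is pro-$\ell$ and $K=K_pK^p$ is neat for every compact open $K_p$. Up to Section \ref{sec-perfect} the group $K_p$ is arbitrary. Let $\Sh^\tor_K$ be a smooth projective toroidal compactification, which we normalize in the covers of deeper level. We write $\Sh_\infty$, $\Sh^*_\infty$ and $\Sh^\tor_\infty$ for the limits over $K_p$, and $d$ for the dimension. The log canonical bundle $\omega$ descends to an ample line bundle on $\Sh^*_K$.

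Let $\Fl$ be the flag variety of modifications of type $\mu$ of the trivial $G$-bundle on the Fargues--Fontaine curve. It is a v-cover of an open substack $\Bun_{G,\mu}\subseteq\Bun_G$. The stack $\Sht_{\cG,\mu}$ of shtukas bounded by $\mu$ maps to $\Bun_{G,\mu}$ and has generic fiber $[\Fl/\cG(\Z_p)]$. For a $G$-bundle $\cE$ over a perfectoid space $T$ with an untilt, let $\Fl(\cE)$ be the flag variety of its modifications of type $\mu$. Let $\cM_\infty(\cE)$ be the space of such modifications with a trivialization. It is a $G(\Q_p)$-torsor over the open admissible locus of $\Fl(\cE)$, and $\cM_K(\cE):=\cM_\infty(\cE)/K_p$ is smooth over $T^\sharp$.

We will use the following known results.

\begin{theorem}[{\cite{DLLZ}, \cite[\S 4.4]{BP}, \cite[\S 4]{RC}}]\label{ht}
The Hodge--Tate period map extends to a $K_p$-equivariant map $\HT\colon\Sh^\tor_\infty\to\Fl$. The completion of the resulting bundle $\cE$ at the leg is given by the horizontal sections over $\cO\mathbb{B}^+_{\mathrm{dR},\log}$ of the canonically extended de Rham torsor. In particular its fiber at the leg is, $K_p$-equivariantly, the pullback of this torsor, and the modification is given by the Hodge filtration.
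\end{theorem}

Thus the Kodaira--Spencer map identifies the log tangent bundle with the tangent space of $\Fl(\cE)$ at the given modification, and $\HT^*\omega_{\Fl}^{-1}\cong\omega$ over $C$.

The dimension of a subset of a rigid space is understood as the supremum of its Krull dimensions over all extensions of the base field. It bounds the transcendence degrees of the residue fields of the valuations in it.

\begin{theorem}\label{flags}
\begin{enumerate}
\item[1)] The Newton stratum of $\Fl$ attached to $b$ has codimension $\langle2\rho,\nu_b\rangle$, cf.\ \cite[Proposition 4.2.23]{CS}, \cite[\S 5]{CFS}.
\item[2)] A connected, smooth, partially proper rigid space over $C$ stays connected after removing a closed generalizing subset of smaller dimension, cf.\ \cite[Corollary 4.11]{Han}.
\item[3)] For $b\in B(G,\mu)$ the admissible locus of $\Fl(\cE_b)$ is geometrically connected, cf.\ \cite[Theorem 1.1]{GL1}.
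\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{An}]\label{ans}
Every $\cG$-torsor on the punctured spectrum of $\Ainf$ is trivial. Hence every $\cG$-shtuka over $\Spa C^\flat$ with leg at $C$ is given by the trivial torsor and a Frobenius $g\in\cG(\Ainf[1/\xi])$.
\end{theorem}

Let $\Spa(R,R^+)$ be affinoid perfectoid with an untilt. An element $g$ of $G(W(R^+)[1/p\xi])$ defines a $G$-bundle $\cE_g$ over $\Spd R^+$. The next lemma is standard, cf.\ \cite{Gl}, \cite[\S 2.2]{PR}. Both parts follow by iterating the equation $\alpha g_1=g_2\varphi(\alpha)$.

\begin{lemma}\label{frob}
\begin{enumerate}
\item[1)] If $g_1\equiv g_2$ modulo $[\varpi]$ for a pseudo-uniformizer $\varpi$, then there is a unique isomorphism $\cE_{g_1}\cong\cE_{g_2}$ over $\Spd R^+$ which is the identity modulo $[\varpi]$.
\item[2)] Let $R=C'$ be an algebraically closed field. Every isomorphism $\cE_{g_1}\cong\cE_{g_2}$ over $\Spa C'$ extends to $\Spd\cO_{C'}$. If $g_i\in G(W(\cO_{C'})[1/p])$, its coefficients lie in the completion $B^+$ of $W(\cO_{C'})[1/p]$ for the Gauss norms $|\cdot|_\rho$. If the $g_i$ define shtukas, then every isomorphism of these has coefficients in $W(\cO_{C'})$.
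\end{enumerate}
\end{lemma}

\section{The period map on the minimal compactification}

Let $P$ be a projective space over $C$ of any dimension $\geq0$. We call an open subset of $\Fl_C\times P$ \emph{standard} if it has the form
\[
U=\{|s_i|\leq|s_0|\text{ for all }i\}
\]
for generating sections $s_0,\dots,s_n$ of $\omega_{\Fl}^{-a}\boxtimes\cO(a')$ with $a,a'>0$.

The absolute integral closure of a normal variety is its normalization in the algebraic closures of its function fields, viewed as a limit of diamonds. Its completed residue fields are algebraically closed. Hence a function on it is locally congruent modulo $p$ to a function from a finite cover.

\begin{lemma}\label{approx}
For $K_p$ small and some $m\geq1$ there are sections $s_i'$ of $\omega^{am}\boxtimes\cO(a'm)$ on $\Sh^*_{K,C}\times P$ such that
\[
|s_i'-s_i^m|\leq|p|\max_j|s_j|^m\quad\text{on }\Sh^\tor_{\infty,C}\times P.
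\]
\end{lemma}
\begin{proof}
For $K_p$ small, the lattice $\sum\cO^+s_i$ and the classes of the $s_i$ in its reduction modulo $p$ are $K_p$-invariant. Lift the absolute integral closure of $\Sh^\tor_{K,C}\times P$ to infinite level and approximate the $s_i$ locally on it. By Raynaud's theory of formal models and GAGA, some finite Galois cover has a normal projective model $\mathcal{X}$, over a finite extension of $\cO_{\breve E}$, on which the lattice is a line bundle $\cL$ and the $s_i$ define generating sections of $\cL/p$.

Thus $\cL$ is semiample on the special fiber. It is semiample on the generic fiber because $\omega$ is. By Witaszek's theorem \cite[Theorem 1.2]{Wi}, these two facts imply that $\cL$ is semiample. Let $\mathcal{X}\to\mathcal{X}^*$ be its contraction. A power of $s_i$ modulo $p$ descends to $\mathcal{X}^*$ by \cite[Lemma 1.4]{Ke}, and a further power lifts to $\mathcal{X}^*$ by Serre vanishing. We take for $s_i'$ the norms of these lifts.
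\end{proof}

We call a diamond $Z$ over $C$ \emph{affinoid} if $Z=\Spd(\cO(Z),\cO^+(Z))$. The diamond of a Tate pair $(B,B^+)$ is affinoid: if $\tilde B$ is a perfectoid pro-finite \'etale cover of $B$ with group $\Gamma$, then it is also such a cover of $\tilde B^\Gamma$. Thus limits of affinoid diamonds are affinoid.

\begin{proposition}\label{affinoid}
\begin{enumerate}
\item[1)] The map $\HT$ factors through $\Sh^*_\infty$. Functions on the preimage in $\Sh^\tor_\infty$ of an open subset of $\Sh^*_\infty$ descend to this subset.
\item[2)] The preimage in $\Sh^*_{\infty,C}\times P$ of a standard open $U$ is the limit of affinoids $\cW_K\subseteq\Sh^*_{K,C}\times P$. There are functions $f_i\equiv(s_i/s_0)^m$ modulo $p$ which define a finite map from $\cW_K$ to the closed unit polydisc.
\item[3)] If $T\to\Fl_C$ is affinoid perfectoid, then $Z_T:=T\times_{\Fl}\Sh^*_\infty$ is affinoid.
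\end{enumerate}
\end{proposition}
\begin{proof}
The $s_i'$ generate an ample line bundle, and the preimage of $U$ is the locus where $|s_i'|\leq|s_0'|$ for all $i$. This gives 2) with $f_i=s_i'/s_0'$. It also shows that $\HT$ maps each geometric fiber of $\Sh^\tor_\infty\to\Sh^*_\infty$ into an affinoid. Such a fiber is a limit of connected proper varieties, so all functions on it are constant by the primitive comparison theorem in degree $0$, cf.\ \cite[Theorem 3.17]{Sch1}. Now 1) follows by v-descent.

For 3), choose generating sections $s_i$ of $\omega_\Fl^{-1}$ and sections $c_i$ of $\omega_\Fl$ on $T$ with $\sum c_is_i=1$. The $c_i$ define a map $T\to P$, and the image of $T$ in $\Fl_C\times P$ avoids the divisor $\sum c_is_i=0$. By quasi-compactness it lies in a standard open $U$. Hence $Z_T=T\times_U\varprojlim\cW_K$ is affinoid.
\end{proof}

\section{A Hartogs lemma}\label{sec-hartogs}

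We call a diamond $T$ over $\Fl_C$ \emph{pro-smooth} if it is covered by partially proper opens, each of which has a pro-finite \'etale cover that is pro-finite \'etale over a partially proper open of some $\Fl_C\times P$. This property passes to partially proper opens and to pro-finite \'etale covers.

\begin{lemma}\label{prosmooth}
The fiber products $\Fl_C\times_{\Bun_G}\dots\times_{\Bun_G}\Fl_C$ are pro-smooth over the first factor.
\end{lemma}
\begin{proof}
Let $T$ be pro-smooth, with $G$-bundle $\cE$. The product $T\times\Spd C$ is pro-finite \'etale over $T\times\Spa k((z^{1/p^\infty}))$. This is the perfectoid punctured open disc over $T$, so $T\times\Spd C$ is pro-smooth. Consider $\Fl(\cE)$ for the second untilt. Locally, after a pro-finite \'etale cover, it is a constant flag variety, and hence covered by split tori. The cover of a torus obtained by extracting all $p$-power roots does not depend on the untilt. Thus $\Fl(\cE)$ is pro-smooth. Finally, $T\times_{\Bun_G}\Fl_C$ is a $G(\Q_p)$-torsor over a partially proper open of $\Fl(\cE)$.
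\end{proof}

\begin{proposition}\label{hartogs}
Let $T$ be pro-smooth, and let $\cO'$ be the structure sheaf for an arbitrary untilt $T\to\Spd\Q_p$. Let $Z_T^\bas\subseteq Z_T$ be the preimage of the basic locus $\Fl^\bas$. Then the restriction map
\[
\cO'^+(Z_T)\to\cO'^+(Z_T^\bas)
\]
is injective. It is bijective if $\Fl\setminus\Fl^\bas$ has codimension at least $2$.
\end{proposition}
\begin{proof}
Let $e\in\{1,2\}$ be a lower bound for the codimension. By descent we may assume that $T$ is pro-finite \'etale over an open of $\Fl_C\times P$. In each projective model of $\Fl_C\times P$ the non-basic locus specializes to a closed subset $N$ of the special fiber, of codimension at least $e$. As the model varies, the preimages of the complements of these subsets exhaust the basic locus. It is therefore enough to treat a standard open $U$ which is the generic fiber of an affine chart $D_+(s_0)$ of such a model, and to replace its basic locus by the preimage $U^\circ$ of the complement of $N$.

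We use Proposition \ref{affinoid}. Take a connected component of $\cW_K$, defined over a finite extension of $\breve E$. Let $A$ be its ring of power bounded elements, and let $B$ be the $p$-completed absolute integral closure of $A$. Then $B$ is perfectoid, and $\overline\cW=\Spa(B[1/p],B)$ lifts to infinite level. The reduction of $A$ is equidimensional of dimension $\dim U$, and finite over the polynomial ring in the $f_i$. Hence there are polynomials $h_1,\dots,h_e$ in the $f_i$ which cut out a subset of codimension $e$ in $\Spec A/p$ and vanish on the preimage of $N$ in $\Spec B/p$. By \cite[Theorem 1.1]{Bh} the $A/p$-module $B/p$ is Cohen--Macaulay. Therefore
\[
H^i_N(B^\flat/p^\flat)=H^i_N(B/p)=0\quad\text{for }i<e.
\]
The space $\overline\cW$ has no non-trivial finite \'etale covers. So the part of $Z_T$ over our component is the quotient of $\overline\cW\times\Sigma$ by a profinite group, for a profinite set $\Sigma$. The vanishing persists for the ring $B_1$ of continuous maps $\Sigma\to B^\flat$.

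By d\'evissage $H^i_N(B_1/\varpi')=0$ for $i<e$ and every pseudo-uniformizer $\varpi'$ of $B_1$. Indeed, if $\varpi'\varpi''$ is a power of $p^\flat$, then $B_1/\varpi'$ embeds into $B_1/\varpi'\varpi''$ with cokernel $B_1/\varpi''$. Thus $H^i_N(B_1'/p^n)=0$ for $i<e$, all $n$, and every untilt $B_1'$ of $B_1$. This is the assertion for $\overline\cW\times\Sigma$ and the preimage of $U^\circ$. We conclude by taking invariants.
\end{proof}

\section{Enlarging the group}\label{sec-large}

Let $z$ be the barycenter of the facet which defines $\cG$. Choose a finite Galois extension $F/\Q_p$ inside $C$ such that $G_F$ is split, $z$ is hyperspecial for $G_F$, and the residue degree of $F$ over $E$ is divisible by the order of the Weyl group of $G$. Let $\cH/\cO_F$ be the reductive model attached to $z$. There is a homomorphism $\cG\to\Res_{\cO_F/\Z_p}\cH$. Choose a totally real field $\mathsf F$ with $\mathsf F\otimes\Q_p=F$, and let
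\[
G'\subseteq\Res_{\mathsf F/\Q}G_{\mathsf F}
\]
be the preimage of $G^{\mathrm{ab}}\subseteq\Res_{\mathsf F/\Q}G^{\mathrm{ab}}_{\mathsf F}$. The diagonal embeds $(G,X)$ into a Shimura datum $(G',X')$ with the same reflex field and the same connected center. The group $G'_{\Q_p}$ is quasi-split. We mark the objects attached to $G'$ by a prime. By \cite[Lemma 2.1.2]{Ki} we can choose $K'^p$ such that $\Sh_\infty\to\Sh'_\infty$ is a closed immersion.

Fix a split maximal torus $\mathsf T_0\subseteq\cH$. A cocharacter of $\Res_{F/\Q_p}\mathsf T_0$ is a tuple of cocharacters of $\mathsf T_0$ indexed by $\tau\in\Gal(F/\Q_p)$, and the Galois group permutes the entries. The class of $\mu$ contains the tuple of the $\mu_\tau$, where $\mu_\tau$ is the dominant representative of $\tau^{-1}(\mu)$.

\begin{lemma}\label{large}
\begin{enumerate}
\item[1)] Every geometric component of $\Sh'_{K'}$ contains a basic special point whose local reflex field is unramified over $E$.
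\item[2)] The non-basic locus of $\Fl'$ has codimension at least $2$. So does the non-admissible locus of $\Fl(\cE_b)$ for the basic $b\in B(G',\mu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The entry $\mu_\tau$ depends only on the coset $\Gal(F/E)\tau$. Choose Weyl group elements $w_\tau$ which are constant on the orbits of the inertia group of $E$, and which take every value equally often on each coset. Then $\lambda=(w_\tau\mu_\tau)_\tau$ is a cocharacter of $\mathsf T_p=G'\cap\Res_{F/\Q_p}\mathsf T_0$. It is fixed by inertia, and its entries have sum zero in the adjoint group.

By weak approximation there is a maximal $\Q$-torus of $G'$ which is elliptic at $\infty$, is conjugate to $\mathsf T_p$ at $p$, and whose splitting field has a Galois group containing the Weyl group of $G'$. It defines a special point. After changing the embedding $\overline\Q\to C$ over the reflex field, the cocharacter of this point is $\lambda$, cf.\ \cite[\S 1.2]{KMS}. Its Newton point is the Galois average of $\lambda$, which is central. Its Hecke translates meet all components. This proves 1).

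It also shows that $\mu$ has trivial Kottwitz invariant in $G'^{\mathrm{ad}}_{\Q_p}=\Res_{F/\Q_p}H$, where $H=G_F^{\mathrm{ad}}$. So the basic $b$ is trivial in the adjoint group, and Theorem \ref{flags} applies to both flag varieties. By Shapiro's lemma it remains to see that $\langle2\rho,\nu\rangle\geq2$ for the Newton point $\nu$ of a non-basic class of $H$ over $F$ with trivial Kottwitz invariant. The fundamental weights are non-negative on $\nu$. Those which belong to simple roots outside the centralizer of $\nu$ take positive integral values, because the Kottwitz invariant is trivial. As $\rho$ is the sum of the fundamental weights, we are done.
\end{proof}

Let $\pi$ be a uniformizer of $F$. The ring $\Ainf\otimes_{\Z_p}\cO_F$ is a product of local rings. The kernel of its map to $\cO_C$ is generated by the element $\xi_1$ which is $\pi-[\pi^\flat]$ in one factor and $1$ in the others. Let $\pi_1\in W(k)\otimes_{\Z_p}\cO_F$ be obtained from it by omitting $[\pi^\flat]$. Set $\xi_\tau=\tau^{-1}(\xi_1)$ and $\pi_\tau=\tau^{-1}(\pi_1)$, and fix an ordering of the $\tau$.

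\begin{definition}
Let $A$ be a perfect $k$-algebra. We call $b\in G'(W(A)[1/p])$ \emph{factorizable} if it has the Kottwitz invariant of $\mu$ at every point, and
\[
b=\Big(\prod_\tau h_\tau\mu_\tau(\pi_\tau)\Big)h
\]
with $h_\tau\in\cH^{\mathrm{der}}(W(A)\otimes\cO_F)$ and $h\in\cH(W(A)\otimes\cO_F)$.
\end{definition}

The product in brackets always lies in $G'$, because its image in the abelianization is a norm from $F$. The same holds with $\xi_\tau$ in place of $\pi_\tau$.

\begin{lemma}\label{factor}
Let $g\in\cG(\Ainf[1/\xi])$ be of type $\mu$. Then $g=(\prod_\tau h_\tau\mu_\tau(\xi_\tau))h$ with $h_\tau$ and $h$ as above, for $A=\cO_{C^\flat}$. In particular $g$ is congruent modulo $[\pi^\flat]$ to a factorizable element.
\end{lemma}
\begin{proof}
In characteristic zero the divisors $\xi_\tau$ are disjoint, and the modification at $\xi_\tau$ is a $C$-point of a flag variety of $\cH$. The group $\cH^{\mathrm{der}}(\Ainf\otimes\cO_F)$ acts transitively on these points. So we can choose the $h_\tau$ one after the other such that $h$ has no pole along any $\xi_\tau$ after inverting $p$. As $(\Ainf\otimes\cO_F)/\xi$ is $p$-torsion free, $h$ has no pole at all.
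\end{proof}

\section{The basic locus}\label{sec-basic}

Let $b\in B(G,\mu)$ be basic, and set $J=J_b(\Q_p)$. Let $\Omega\subseteq\Fl(\cE_b)$ be the admissible locus over $C$, and write $\cM_\infty=\cM_\infty(\cE_b)$. This space is a $J$-torsor over $\Fl_C^\bas$ and a $G(\Q_p)$-torsor over $\Omega$. We consider
\[
Z:=(\Sh_\infty\times_\Fl\cM_\infty)/G(\Q_p)\longrightarrow\Omega .
\]
Its pullback $q$ to $\cM_K$ has as its source the $J$-torsor of isomorphisms $\cE\cong\cE_b$ over $\Sh^\bas_{K,C}$.

\begin{proposition}\label{proetale}
Over every quasi-compact open of $\Omega$ the map $Z\to\Omega$ is pro-finite \'etale.
\end{proposition}
\begin{proof}
A boundary point of $\Sh^\tor_\infty$ is fixed by some $u\neq1$ in $K_p$, namely by its local monodromy. By Theorem \ref{ht}, $u$ defines an automorphism of $\cE$ which is trivial on the fiber at the leg. For a basic bundle this is impossible. Hence the boundary does not meet the basic locus, and $Z\to\Omega$ is proper.

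Next we describe $q$ locally. \'Etale locally on $\Sh_K^\bas$ the $J$-torsor reduces to a torsor $\tilde\cW\to\cW$ under a torsion free compact open subgroup $J_0$. By \cite{Har} we may assume that $\cW$ is the generic fiber of a strictly semistable affine formal scheme over a finite extension of $\cO_{\breve E}$, and that it has \'etale coordinates. By Theorem \ref{ht} the associated local systems have all Hodge--Tate weights zero. At a classical point their monodromy is therefore finite by Sen's theorem, and hence trivial. A cover which is ramified along the special fiber is ramified at some classical point, cf.\ \cite[Lemma 2.4]{KS}. By purity of the branch locus, $\tilde\cW\to\cW$ thus comes from a pro-finite \'etale cover of the formal scheme.

We pass to $C$. Translations in the coordinates by a small polydisc act on $\cW$, trivially modulo $p$. Hence they lift to $\tilde\cW$. On the orbit of a point above a classical point, the isomorphism $\cE\cong\cE_b$ gives a horizontal trivialization of the de Rham torsor. So the derivative of $q$ along the translations is the Kodaira--Spencer isomorphism. By density this holds on all of $\tilde\cW$.

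Shrinking $J_0$ and replacing $\cW$ by the corresponding cover, we can approximate $q$ as well as we like by a map $q_0\colon\cW\to\cM_K$. Then $q_0$ is \'etale. We apply the inverse function theorem on the translation orbits, with constants which are uniform by quasi-compactness. It gives a unique automorphism $\psi$ of $\tilde\cW$ which moves each point by a small translation and satisfies $q\circ\psi=q_0$. Thus $q$ is locally a $J_0$-torsor over a space which is \'etale over $\cM_K$.

For $j$ near $1$ the action $\psi j\psi^{-1}$ on this torsor has an intrinsic description. Through each point of $Z$ there is a unique section of $Z\to\Omega$ over a polydisc of a locally uniform radius. One applies $j$, and returns to the original fiber along this section. Over a quasi-compact open of $\Omega$ finitely many charts suffice, so these actions glue to a free action of a small open subgroup $J_1$. For each open $J_2\subseteq J_1$ the quotient by $J_2$ is \'etale and proper, hence finite \'etale.
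\end{proof}

\begin{proposition}\label{basic}
For the group $G'$ we have $Z\cong I\times\Omega$ with $I=\pi_0(Z)$. The group $J$ has open orbits on $I$, and
\[
\Sh'^{\,\bas}_{\infty,C}=(I\times\cM_\infty)/J=[I/J]\times_{\Bun_{G'}}\Fl'_C .
\]
\end{proposition}
\begin{proof}
By Theorem \ref{flags}, removing a closed subset of smaller dimension does not disconnect finite \'etale covers. Hence isomorphisms of pro-finite \'etale covers extend uniquely over such subsets.

Write an open cell of $\Fl(\cE_b)$ as $\exp(\mathfrak n)o$. There is a dense Zariski open $\mathfrak n^\circ\subseteq\mathfrak n$ such that $(g,v,t)\mapsto g\exp(tv)o$ extends to a morphism
\[
\mathrm{ev}\colon H\times\PP^1\to\Fl(\cE_b),\qquad H=G'_C\times\mathfrak n^\circ .
\]
This morphism is equivariant and therefore smooth. By Lemma \ref{large} the curves which are not contained in $\Omega$ form a closed subset of $H$ of codimension at least $1$. On its complement $\mathrm{ev}_0^*Z\cong\mathrm{ev}_1^*Z$, because $\PP^1$ is simply connected. This isomorphism extends to the preimage of $\Omega\times\Omega$ under $(\mathrm{ev}_0,\mathrm{ev}_1)$.

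The map $(\mathrm{ev}_0,\mathrm{ev}_1)$ is smooth. Its fibers are Zariski open in cosets of a parabolic subgroup, so they are connected. Thus the isomorphism descends to a dense Zariski open of $\Omega\times\Omega$, and then extends to $\Omega\times\Omega$. Restricting to a fiber shows that $Z$ is constant over the connected space $\Omega$. The action constructed in the previous proof is now the action on $I$, so the orbits are open.
\end{proof}

\section{Extending the uniformization}\label{sec-igusa}

By Proposition \ref{basic} the groupoid $\Fl'_C\times_{\Bun_{G'}}\Fl'_C$ acts on the basic locus of $\Sh'_{\infty,C}$. This action extends the action of $G'(\Q_p)$ and commutes with the prime-to-$p$ Hecke maps.

\begin{theorem}\label{igusa}
This action extends uniquely to $\Sh'^*_{\infty,C}$, with the same compatibilities. It descends to an action $\Theta$ of $\Fl'\times_{\Bun_{G'}}\Fl'$ on $\Sh'^*_\infty$. Hence there is a proper map $\Igs'^*\to\Bun_{G',\mu}$ with
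\[
\Sh'^*_\infty=\Igs'^*\times_{\Bun_{G'}}\Fl' .
\]
All of this descends further from $\breve E$ and $k$ to $E$ and its residue field.
\end{theorem}
\begin{proof}
Let $U\subseteq\Fl'_C$ be standard, with preimage $\varprojlim\cW_K$. Let $T$ be the part of the groupoid whose target lies in the partially proper interior of $U$. It is pro-smooth over the source by Lemma \ref{prosmooth}. The action on the basic locus gives homomorphisms $\cO^+(\cW_K)\to\cO'^+(Z_T^\bas)$, where $\cO'$ belongs to the untilt of the target. By Proposition \ref{hartogs} and Lemma \ref{large} they take values in $\cO'^+(Z_T)$. We obtain maps $Z_T\to\varprojlim\cW_K$. By the injectivity in Proposition \ref{hartogs} these maps glue, lie over the target map, define an action and have the stated compatibilities.

An element $\sigma\in\Gal(C/\breve E)$ now acts on $\Sh'^*_{\infty,C}$ in two ways: by the Galois action, and through the arrows $y\to\sigma y$ of the groupoid. We must show that they agree. Their ratio $a_\sigma$ is $C$-linear and commutes with $K'_p$, so it induces an automorphism of the rigid space $\Sh'^*_{K',C}$. On the basic locus it is given by the Galois action on $I$.

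Take a special point as in Lemma \ref{large}. By the reciprocity law, $\Gal(C/\breve E)$ acts on it through $\mathsf T_p(\Q_p)$, by the reflex norm of a Lubin--Tate character. This character is crystalline. So the point defines a Galois invariant point of $Z$, and hence an invariant element of $I$. Its $J$-orbit is open and pointwise invariant. Thus $a_\sigma$ is the identity on a non-empty open of each component of $\Sh'^*_{K',C}$, and so $a_\sigma=1$.

The construction is canonical, hence equivariant for $\Gal(C/E)$. This gives the last assertion.
\end{proof}

By a \emph{stratum} $B$ of $\Sh'^*$ we mean the interior, or the union of the boundary components which belong to one conjugacy class of rational parabolic subgroups $Q$. Each $B_{K'}$ is smooth, and the toroidal strata above it are smooth over it.

\begin{lemma}\label{strata}
The action $\Theta$ preserves each stratum $B$. For a geometric point $x$ of $B_\infty$ the resulting map $\Theta_x\colon\cM_{K'}(\cE_x)\to B_{K'}$ is smooth. It is \'etale if $B$ is the interior.
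\end{lemma}
\begin{proof}
Pass to the limit over $K'^p$ as well. As $\Theta$ commutes with the Hecke action, it preserves stabilizers in a small compact open subgroup of $G'(\Q_\ell)$. For a point of type $Q$ this stabilizer contains an open subgroup of the unipotent radical of $Q$, and it is normal in the closure of an arithmetic subgroup of the centralizer of the boundary component. So its Zariski closure has the same unipotent radical as a conjugate of $Q$. It therefore determines the stratum.

It is enough to prove smoothness at the base point of $\cM_{K'}(\cE_x)$. Let $f\in\cO(\cW_{K'})$. We claim that the differential of $f\circ\Theta_x$ at the base point corresponds under Kodaira--Spencer to the logarithmic form $df$, taken at any point of $\Sh'^{\tor}_\infty$ above $x$. By Proposition \ref{affinoid}, both sides are sections on $\varprojlim\cW_{K'}$ of a v-vector bundle pulled back from $\Fl'$. They agree on the basic locus, where $\Theta_x$ is a local inverse of the map $q$ of Section \ref{sec-basic}. So they agree by Proposition \ref{hartogs}. Finally, the log tangent bundle surjects onto the tangent bundle of $B_{K'}$.
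\end{proof}

Let $\Igs'\subseteq\Igs'^*$ be the open stratum. We now return to $G$.

\begin{lemma}\label{subgroup}
The groupoid $\Fl\times_{\Bun_G}\Fl$ preserves $\Sh_\infty\subseteq\Sh'_\infty$. The quotient $\Igs$ is a closed substack of $\Igs'\times_{\Bun_{G'}}\Bun_{G,\mu}$, and the maps $\Theta_x\colon\cM_K(\cE_x)\to\Sh_K$ are \'etale.
\end{lemma}
\begin{proof}
The basic class of $G$ maps to that of $G'$. So the space $Z$ for $G$ is closed in $I\times\Omega$, where $\Omega$ is the period domain for $G$. Its intersection with $\{i\}\times\Omega$ is Zariski closed. If this intersection is non-empty, then it contains a polydisc by Proposition \ref{proetale}, and hence is everything by Theorem \ref{flags}. This proves the claim on the basic locus.

Now pull back along $\Theta$ the functions which vanish on the image of $\Sh_\infty$. By the injectivity in Proposition \ref{hartogs} for $G$, they vanish on $\Sh^*_\infty\times_{\Bun_G}\Fl$. As $\Theta$ preserves the interior, the claim follows. The maps $\Theta_x$ are injective on tangent spaces by Lemma \ref{strata}, and both sides have dimension $d$.
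\end{proof}

\begin{lemma}\label{open}
Let $T$ be a perfectoid space over $C^\flat$, and let $f_1,f_2$ be two maps from $T$ to $\Igs$, or to one stratum of $\Igs'^*$. Then $\Isom(f_1,f_2)\to T$ is partially proper, and every open subspace of the source surjects as a v-sheaf onto an open subspace of $T$. For $\Igs$ and $\Igs'$ the map is \'etale.
\end{lemma}
\begin{proof}
Partial properness is inherited from isomorphisms of bundles. Let $B$ be $\Sh$, respectively the given stratum. After an \'etale and a pro-finite \'etale cover of $T$ we can lift $f_2$ to $x_2\colon T\to B_\infty$. The map $f_1$ defines maps $\cM_K(\cE_1)\to B_K$. Let $N_K\subseteq\cM_K(\cE_1)$ be the fiber over $x_2$. It is smooth over $T^\sharp$ by Lemmas \ref{strata} and \ref{subgroup}. Moreover
\[
\Isom(f_1,f_2)=\varprojlim\nolimits_{K_p}N_K ,
\]
and the maps to the $N_K$ are quasi-compact and surjective, because the fibers of $B_\infty\to B_K$ are $K_p$-orbits. Smooth maps are open and have sections \'etale locally on their images. This proves the assertion on open subspaces. In the interior $K_p$ acts freely, so $\Isom(f_1,f_2)=N_K$ is \'etale.
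\end{proof}

\begin{lemma}\label{aut}
The automorphism group of a geometric point of $\Igs'$ is discrete and torsion free.
\end{lemma}
\begin{proof}
It is discrete by Lemma \ref{open}. Let $\gamma$ be an element of finite order. The group $\mathrm{Aut}(\cE_b)$ is a semidirect product of $J_b(\Q_p)$ and an iterated extension of $\Q_p$-vector spaces. So we may assume that $\gamma$ lies in $J_b(\Q_p)$, and hence in a maximal torus $\mathsf T$ of $J_b$.

As $G'_{\Q_p}$ is quasi-split and $b\in B(G',\mu)$, the torus $\mathsf T$ has a cocharacter in the class of $\mu$ whose Galois average is $\nu_b$, cf.\ \cite[Corollary 1.1.17]{KMS}. Modify $\cE_b$ by this cocharacter. The new bundle carries an action of $\mathsf T$, and all its root spaces have degree zero. So it is semistable, and therefore trivial. Now $\gamma$ becomes an element of finite order in $G'(\Q_p)$ which fixes a point of $\Sh'_\infty$. By neatness $\gamma=1$.
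\end{proof}

\section{Igusa structures over perfect rings}\label{sec-perfect}

Let $A$ be a discrete perfect $k$-algebra, and let $b\in G'(W(A)[1/p])$. An \emph{Igusa structure} over a v-sheaf $T\to\Spd A$ is a lift of $\cE_b\colon T\to\Bun_{G'}$ to $\Igs'^*$.

\begin{proposition}\label{affine}
Assume that $b$ is factorizable, or that $A=k$ and $b\in B(G',\mu)$. There is a perfect $A$-algebra $\cA_b$ such that the Igusa structures over an affinoid perfectoid $\Spa(R,R^+)$ are the $A$-algebra maps $\cA_b\to R^\circ$. Closed unions of strata are defined by ideals of $\cA_b$.
\end{proposition}
\begin{proof}
Let $Z=\Spd A\times_{\Bun_{G'}}\Igs'^*$ and $\K=k((\varpi^{1/p^\infty}))\subseteq C^\flat$, with $\varpi=p^\flat$. Then $T=\Spd A\times\Spa\K$ is affinoid perfectoid, and $Z_\K=Z\times\Spa\K$ is proper over it.

There is a pro-finite \'etale cover $\tilde T\to T\times_\K C^\flat$ over which $\cE_b$ lifts to $\Fl'_C$. This is clear for $A=k$. For factorizable $b$, replace each $\pi_\tau$ by $\xi_\tau$. By Lemma \ref{frob} this does not change the bundle. It exhibits the bundle as a modification of type $\mu$ of a $G'$-bundle with trivial Kottwitz invariant, whose pushout to $\Res_{F/\Q_p}G_F$ comes from an $\cH(\cO_F)$-torsor. We take this torsor for $\tilde T$. By Proposition \ref{affinoid} the diamond $Z_{\tilde T}$ is affinoid.

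We claim that $\cO^+(Z_\K)\to H^0(Z_\K,\cO^+/\varpi)$ is almost surjective, where $\cO$ is the structure sheaf in characteristic $p$. The product $Z_\K\times\Spa k((z^{1/p^\infty}))$ is the perfectoid punctured open disc over $Z_\K$. Pull back a section $f$ of $\cO^+/\varpi$ along the projection which sends $\varpi$ to $z$, and expand it as $\sum f_\alpha z^\alpha$ with $\alpha\in\Z[1/p]$. On the annulus $|\varpi|^{\lambda_2}\leq|z|\leq|\varpi|^{\lambda_1}$ the coefficient $f_\alpha$ is almost a section of $I_\alpha/I_{\alpha-1}$, where
\[
I_\alpha=\varpi^{-\min(\lambda_1\alpha,\lambda_2\alpha)}\cO^+ .
\]
Let $\lambda_1\to0$ and $\lambda_2\to\infty$. For $0\leq\alpha<1$ we obtain power bounded functions $f_\alpha$ on $Z_\K$. The other terms are almost zero on the circle $|z|=|\varpi|$. Setting $z=\varpi$ proves the claim.

By almost purity the claim passes to $Z_{\tilde T}$. Hence $W(\cO^+(Z_{\tilde T}))/\xi\to\cO^{\sharp+}(Z_{\tilde T})$ is an almost isomorphism, as one checks modulo $p$. So the affinoid diamond $Z_{\tilde T}$ is affinoid perfectoid. By almost purity again, so is $Z_\K$.

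Now expand a power bounded function $f$ on $Z_\K$ in the same way. Boundedness gives $f=\sum_{\alpha\geq0}f_\alpha z^\alpha$ with $|f_\alpha|\leq1$. By uniqueness of the expansion, the two pullbacks of $f_\alpha$ to $Z\times\Spa\K\times\Spa\K$ agree. So $f_\alpha$ lies in the ring $\cA_b$ of power bounded functions on $Z$. The supremum norm of an element of $\cA_b$ is $0$ or $1$, as one sees by applying the automorphism $\varpi\mapsto\varpi^p$ of $\K$. Setting $z=\varpi$ we find $\cO(Z_\K)=\cA_b\widehat\otimes_k\K$. As $Z$ is partially proper over $\Spd A$, this is the first assertion.

A closed union of strata is Zariski closed in $Z_{\tilde T}$. By \cite[Theorem 7.4]{BS2} it is given by a quotient of the ring of functions. Comparing coefficients shows that it is given by a quotient of $\cA_b$.
\end{proof}

In particular the Igusa structures over discrete perfect $A$-algebras are represented by the affine scheme $\Spec\cA_b$. Moreover, an Igusa structure over $\Spa(R,R^\circ)$ extends to $\Spd R^\circ$. If $R=C'$ is an algebraically closed field, this extension is unique, because $\Spa C'$ is dense in $\Spd\cO_{C'}$. With Lemma \ref{frob} we see that geometric points of $\Igs'^*$, and their isomorphisms, \emph{specialize} canonically to the residue field of $C'$.

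The following statement is crucial for us. It is false without the Igusa structures.

\begin{proposition}\label{separated}
Let $V$ be a perfect valuation ring over $k$, and let $b_1,b_2\in G'(W(V)[1/p])$ be factorizable and equipped with Igusa structures over $V$. Let $\alpha\in G'(W(\operatorname{Frac}V)[1/p])$ be an isomorphism between these data over the fraction field. Then $\alpha$ is an isomorphism over $V$.
\end{proposition}
\begin{proof}
Embed $G'$ into some $\mathrm{SL}_r$ and write $\alpha=\sum_{i\geq-e}[a_i]p^i$, entry by entry. By Proposition \ref{affine} the isomorphisms with denominator at most $p^e$ form an affine $V$-scheme $Q$, which is closed in the scheme of all such matrices. So it suffices to prove that the $a_i$ are integral.

Fix $n$, and set $\alpha_n=\sum_{i<n}[a_i]p^i$. Consider the primes $\mathfrak q$ of $V$ such that $\alpha_n$ is defined over $V_{\mathfrak q}$ and its reduction at $\mathfrak q$ is congruent modulo $p^n$ to a geometric point of $Q$. They form a non-empty pro-constructible set, so there is a largest one. Suppose that it is not the maximal ideal. Replace $V$ by an extension of $V/\mathfrak q$ with the same spectrum, and $\alpha$ by that point of $Q$. Then $V$ is not a field, and we must find a non-zero prime in our set.

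Let $t$ be the point of $T=\Spd V\times\Spa C^\flat$ given by the Gauss extension of the trivial norm on $V$. By the last assertion of Proposition \ref{affine}, both maps $T\to\Igs'^*$ land in one stratum on a partially proper neighborhood of $t$. We may assume that $\alpha_n$ is defined there. Fix $0<\rho<1$. The isomorphisms $\alpha'$ with
\[
|\alpha'-\alpha_n|_\rho<\rho^{n-1}
\]
form a partially proper open subspace of the space of all isomorphisms, and it contains $\alpha$ above $t$. By Lemma \ref{open} its image is a neighborhood of $t$ in the Berkovich space. As $V$ is not a field, the trivial norm is a limit of seminorms which are bounded by $1$ on $V$ and have non-zero center. So there are an algebraically closed field $C'$, a map $V\to\cO_{C'}$ with center $\mathfrak p\neq0$, and an isomorphism $\alpha'$ over $C'$ satisfying the inequality.

By Lemma \ref{frob} the entries of $\alpha'$ lie in $B^+$. Choose a matrix $y$ over $W(\cO_{C'})[1/p]$ with $|\alpha'-y|_\rho<\rho^{n-1}$. Then $\alpha_n-y=\sum[c_i]p^i$ with $|c_i|<1$ for $i<n$. Hence the $a_i$ with $i<n$ lie in $\cO_{C'}$, so they are defined over $V_{\mathfrak p}$. Moreover the specialization of $\alpha'$ is congruent to that of $\alpha_n$ modulo $p^n$. It is therefore a point of $Q$, and $\mathfrak p$ lies in our set.
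\end{proof}

\section{A specialization map}\label{sec-sp}

From now on $K_p=\cG(\Z_p)$. A \emph{marked shtuka} over a perfect $k$-algebra $A$ is a $\cG$-torsor on $W(A)$, with a Frobenius after inverting $p$, and with an Igusa structure over $\Spd A$ on the associated $G'$-bundle.

Let $\overline\Sh$ be the absolute integral closure of $\Sh^*_K$, and let $\Pi$ be its Galois group. We view $\overline\Sh$ as a diamond over $C$, and lift it to $\Sh^*_\infty$. Through $\HT$ it carries a $\Pi$-equivariant shtuka $\cP$. Set
\[
R^+=\prod_{x\in\overline\Sh(C)}\cO_{C^\flat},\qquad R=R^+[1/p^\flat],\qquad T=\Spa(R,R^+),\qquad A=R^+/R^{\circ\circ}.
\]
By a \emph{model} we mean a normal, flat, projective $\cO_{\breve E}$-scheme $\cY$ whose generic fiber is a finite Galois cover of $\Sh^*_K$ dominated by $\overline\Sh$. The tautological map $\Spec R^{\sharp+}\to\cY$ is a v-cover of schemes, by flatness and the model completeness of algebraically closed valued fields. Hence $T\to\overline\Sh$ and $\Spd R^+\to\cY^\blacklozenge$ are v-covers. So is $\Spec A\to Y$, where $Y$ is the perfection of the special fiber of $\cY$.

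By Theorem \ref{ans} the shtuka at $x$ is given by some $g_x\in\cG(\Ainf[1/\xi])$. The element $g=(g_x)_x$ of $\cG(W(R^+)[1/\xi])$ defines the pullback of $\cP$ to $T$. Indeed, both shtukas are given by maps $T\to\Fl$, and we can arrange that these agree at all $x$. By Lemma \ref{factor}, $g$ is congruent to a factorizable element over the discrete ring $R^+$. As $R^+=R^\circ$, Lemma \ref{frob} and Proposition \ref{affine} extend the Igusa structure from $T$ to $\Spd R^+$. We obtain a map
\begin{equation}\label{themap}
\Spd R^+\longrightarrow\Igs'^*\times_{\Bun_{G'}}\Sht_\cG ,
\end{equation}
and by restriction a marked shtuka over $A$.

\begin{lemma}\label{glue}
Let $u_1,u_2\colon\Spa(C',C'^+)\to T$ be geometric points whose images in $\overline\Sh$ agree, or differ by a given element of $\Pi$. The induced isomorphism $u_1^*\cP\cong u_2^*\cP$ is defined over $W(C'^+)$. It reduces to an isomorphism of marked shtukas over $V=C'^+/C'^{\circ\circ}$.
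\end{lemma}
\begin{proof}
By Lemma \ref{frob} it is defined over $W(\cO_{C'})$. It respects the Igusa structures, and so it specializes to an isomorphism of marked shtukas over $\operatorname{Frac}V$. By Proposition \ref{separated} the coefficients of the latter lie in $W(\operatorname{Frac}V)\cap W(V)[1/p]=W(V)$.
\end{proof}

Thus $\cP$ extends to a $\Pi$-equivariant torsor under $\cG(W(\cO^{\flat+}))$ with Frobenius on the v-site of $\overline\Sh$. Let $M$ be the module associated with the representation $\Lambda=\operatorname{Lie}\cH$ of $\cG$ over $\Z_p$. Its determinant is trivial, and $\xi M\subseteq\varphi^*M\subseteq\xi^{-1}M$.

For lattices $M_2\subseteq M_1$ over the Witt vectors of a perfect scheme, let $\delta(M_1,M_2)$ be the determinant line bundle of $M_1/M_2$ from \cite[\S 5]{BS1}. We extend this multiplicatively to all pairs of lattices. For a constant lattice $M_1$, the bundle $\delta(M_1,-)$ is ample on the Witt vector affine Grassmannian, cf.\ \cite[\S 8]{BS1}.

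We need the analogous construction at a leg in characteristic zero. Let $M_2\subseteq M_1$ be finite free $W(C'^+)$-modules which agree after inverting $\xi$. If they are different, then $M_1/M_2$ has a quotient which is free of rank one over $W(C'^+)/\xi$. By induction $M_1/M_2$ has a filtration with such graded pieces. Their tensor product $\delta(M_1,M_2)$ is a lattice in the determinant of the $B^+_{\mathrm{dR}}$-module $(M_1/M_2)[1/p]$. It does not depend on the filtration. Indeed, by the Jordan--H\"older argument it suffices to compare two filtrations which differ in one step, and then the subquotient in question is free of rank two over $W(C'^+)/\xi$. Over $R^+$ we use the product of the filtrations at the points $x$.

By Lemma \ref{glue} we obtain an $\cO^+$-line bundle $\delta(M,\varphi^*M)$ on $\overline\Sh$. After twisting by a power of $\xi/\xi^2$, Theorem \ref{ht} identifies it with a lattice
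\[
\omega^+\subseteq\omega^c,\qquad c=\pm2[F:\Q_p].
\]
The resulting norm on $\omega^c$ depends only on the shtuka at each point of $\Sh^*_K(C)$. So it is invariant under $\Gal(C/E)$ and under the prime-to-$p$ Hecke maps.

\begin{lemma}\label{model}
For every $n$ there is a model $\cY$ on which $\omega^+$ is a line bundle $\cL$, and such that the shtuka over $A$, truncated at level $n$, descends to $Y$. The restriction $L$ of $\cL$ to $Y$ is $\delta(M,\varphi^*M)$, up to torsion.
\end{lemma}
\begin{proof}
The reduction of the truncation is a torsor under $H(\cO^+/\cO^{\circ\circ})$ for a perfectly finitely presented affine group $H$, together with finitely presented extra data. The functor $\cO^+/\cO^{\circ\circ}$ commutes with cofiltered limits of affinoid perfectoid spaces. So such v-torsors are \'etale locally trivial, cf.\ \cite[\S 2]{He}. On $\overline\Sh$ every \'etale cover is refined by an open cover. Finally, the ringed space $(|\overline\Sh|,\cO^+/\cO^{\circ\circ})$ is the limit of the $Y$ over all models, so our data descend to one of them. The same argument shows that $\omega^+$ is locally generated by a section from a finite cover, and hence is a line bundle on some model. The last assertion follows by reducing the filtrations above.
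\end{proof}

We choose $n$ so large that over every algebraically closed field the truncation determines the isomorphism class of our shtukas, cf.\ \cite[Main Theorem A]{Va}. We also require that the iterates of Frobenius used in Section \ref{sec-semiample} are defined to sufficient precision. The iterates needed depend only on the rank of $\Lambda$.

\begin{lemma}\label{descent}
Let $Y'$ be a quasi-compact, quasi-separated perfect $Y$-scheme. Let $s$ be a section of $L^m$ on $\Spec A\times_YY'$, with $m\geq0$ sufficiently divisible. Assume that over each geometric point of $Y'$ the values of $s$ are compatible with all isomorphisms of marked shtukas. Then $s$ descends to $Y'$.
\end{lemma}
\begin{proof}
Two geometric points of $\Spec A$ which have the same image in every model come from a geometric point of $T\times_{\overline\Sh}T$. By Lemma \ref{glue} the section $s$ has the same value at both. By quasi-compactness and v-descent, $s$ descends to $Y_1\times_YY'$ for some model $\cY_1\to\cY$. This map of models is the composite of a proper map with connected fibers and the quotient by a finite Galois group. On perfect schemes every section descends along the first map. Our section descends along the second one by Lemma \ref{glue}.
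\end{proof}

Let $\Gr_\cG$ be the Witt vector affine flag variety. Over an algebraically closed field, the marked shtukas with isocrystal $b$ correspond to the $J_b(\Q_p)$-orbits on
\[
\Gr_\cG\times\Spec\cA_b .
\]
The action on the discrete ring $\cA_b$ is smooth. Over a perfect scheme, the trivializations of a geometrically constant isocrystal form a pro-\'etale $J_b(\Q_p)$-torsor, cf.\ \cite[Theorem I.2.1]{FS}.

\begin{proposition}\label{relation}
The isomorphism class of the marked shtuka at a geometric point of $\Spec A$ depends only on the image of this point in $Y$. The resulting equivalence relation $\sim$ on the geometric points of $Y$ is closed in $Y\times Y$. The bundle $L$ is torsion on each class.
\end{proposition}
\begin{proof}
Over a geometric point $y$ of $Y$ the unmarked shtuka is geometrically constant, by the choice of $n$. Its trivializations form a torsor under its automorphism group $\Gamma$, which is compact open in $J_b(\Q_p)$. So each $\Gamma$-invariant function on $\Spec\cA_b\times y$ gives a function on $\Spec A\times_Yy$. By Lemma \ref{descent} this function is constant. As the invariant functions separate the $\Gamma$-orbits, the first assertion follows.

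The relation is the image of an affine scheme of isomorphisms over $\Spec A\times\Spec A$. So it is pro-constructible. It is stable under specialization by Proposition \ref{separated}, because $\Spec A\to Y$ is a v-cover. Hence it is closed.

Finally, $\Gamma$ acts on the line $L_y$ through a finite quotient. A generator of a power of $L_y$ therefore defines a nowhere vanishing section above the class of $y$, and it descends by Lemma \ref{descent}.
\end{proof}

\section{Semiampleness}\label{sec-semiample}

We start with a general criterion.

\begin{lemma}\label{keel}
Let $Y$ be the perfection of a projective $k$-scheme, let $L$ be nef on $Y$, and let $\sim$ be a closed equivalence relation on $Y$. Assume the following.
\begin{enumerate}
\item[i)] $L$ is torsion on each class.
\item[ii)] $L$ is big on each irreducible closed $V\subseteq Y$ whose geometric generic point is equivalent to only finitely many points of $V$.
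\end{enumerate}
Then $L$ is semiample, and each geometric fiber of its contraction lies in one class.
\end{lemma}
\begin{proof}
By ii) every curve of degree zero lies in one class. As $\sim$ is closed, the second assertion follows from the first.

The hypotheses pass to closed subschemes, and we argue by induction on $\dim Y$. Cutting the components of $Y$ by general hyperplanes, we find a closed $V\subseteq Y$ which meets the classes of the generic points, and whose components are as in ii). By properness $V$ meets every class. Keel's theorem \cite[Theorem 0.2]{Ke} says that $L|_V$ is semiample if it is so on the closure of the union of the subvarieties on which it is not big. This locus has smaller dimension than $V$. Hence $L|_V$ is semiample.

Let $V\to V_1$ be the contraction. The relation descends to $V_1$, where it is finite by i). In characteristic $p$ a finite equivalence relation has a geometric quotient $Q$, cf.\ \cite[Theorem 6]{Ko}. The image of the relation in $Y\times Q$ maps to $Y$ by a universal homeomorphism. So we obtain a morphism $Y\to Q$ whose fibers are the classes. By \cite[Theorem 1.1]{CT} a line bundle which is semiample on all fibers is relatively semiample. Thus by i) a power of $L$ descends to the Stein factorization of $Y\to Q$. There it is ample by ii) and the Nakai--Moishezon criterion.
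\end{proof}

We return to the situation of Section \ref{sec-sp}. Let $r$ be the rank of $\Lambda$, and write $\overline M=M/p$.

\begin{lemma}\label{slope}
The line bundle $L$ is nef. The vector bundle $\overline M\otimes L^e$ is nef for some $e>0$.
\end{lemma}
\begin{proof}
Fix $m$ with $p^m>r(2m+1)$. Restrict to the perfection of a smooth projective curve mapping to $Y$. Let $-a$ be the infimum of the slopes of the quotient bundles of $\overline M$. Then $0\leq a<\infty$, as $\deg\overline M=0$. The lattice $M'=\varphi^{m*}M$ lies between $p^mM$ and $p^{-m}M$, and
\[
\deg\delta(M,M')=(1+p+\dots+p^{m-1})\deg L .
\]
Let $Q$ be a quotient bundle of $M'/p$, and let $M''$ be the kernel of $M'\to Q$. The module $p^{-m}M/M''$ has length at most $r(2m+1)$. Its $p$-adic filtration at the generic point extends to a filtration by vector bundles on the curve. Each of these receives a generically surjective map from $\overline M$, and so has slope at least $-a$. Therefore
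\[
-ar(2m+1)\leq\deg\delta(M,M'')=\deg\delta(M,M')+\deg Q .
\]
As $M'/p$ is the $m$-th Frobenius pullback of $\overline M$, the infimum of the degrees of the $Q$ is at most $-p^ma$. We obtain
\[
0\leq(p^m-r(2m+1))\,a\leq(1+p+\dots+p^{m-1})\deg L ,
\]
and this proves both assertions.
\end{proof}

\begin{theorem}\label{semiample}
The line bundle $\cL$ is semiample on $\cY$. Each geometric fiber of its contraction in characteristic $p$ lies in one class for $\sim$.
\end{theorem}
\begin{proof}
We check condition ii) of Lemma \ref{keel}. Let $V$ be as there, let $b$ be its generic isocrystal, and let $V^b\subseteq V$ be the open Newton stratum.

We first construct sections on $V^b$. Trivialize the isocrystal at the geometric generic point, and let $D\subseteq\Gr_\cG$ be the closure of the resulting point. Its translates under $J_b(\Q_p)$ form a locally finite family, and its stabilizer $J_D$ is compact open. The map from $D$ to the Grassmannian of $\Lambda$ is finite, because $\Lambda$ determines the hyperspecial vertex $z$. On $D$ we have $L\cong\delta(M_1,M)^{p-1}$ for a constant lattice $M_1$. So $L$ is ample on $D$.

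Consider the $J_D$-invariant elements of $\bigoplus_mH^0(D,L^m)\otimes\cA_b$ which vanish where $D$ meets its other translates. As $J_D$ acts on this ring with finite orbits, they separate the $J_D$-orbits on the remaining open subset of $D\times\Spec\cA_b$. They extend to $J_b(\Q_p)$-invariant sections on the union of all translates. By Lemma \ref{descent} they define sections of powers of $L$ on $V^b$, whose ratios generically separate the classes for $\sim$. By the assumption on $V$, these ratios generate a field of transcendence degree $\dim V$.

Next we bound the poles. On $V\setminus V^b$ the smallest Newton slope of some $\bigwedge^jM$ is larger than at the generic point. By Katz's slope estimate \cite[\S 1.5]{Ka}, the $p$-adic valuation of the $m$-th iterate of Frobenius on $\bigwedge^jM$ differs from $m$ times the smallest slope by an amount which is bounded in terms of $r$. So for a large $m$ this valuation jumps wherever the smallest slope does. The generic leading term of the iterate is then a non-zero section of $\mathcal{H}om(\varphi^{m*}\bigwedge^j\overline M,\bigwedge^j\overline M)$ which vanishes at these points.

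Taking the product over $j$, we get a tensor construction $\mathcal{V}$ in $\overline M$ and its Frobenius twists, and a non-zero map $\mathcal{V}\to\cO_V$ which vanishes on $V\setminus V^b$. Note that $\overline M^\vee\cong\bigwedge^{r-1}\overline M$. By Lemma \ref{slope} the bundle $\mathcal{V}\otimes L^e$ is nef for some $e$. Blow up the image of $\mathcal{V}$, and let $N$ be the exceptional divisor. Then $L^e(-N)$ is nef. The sections constructed above show that $L^{m'}(aN)$ is big for some $m',a>0$. Hence $L^{m'+ae}$ is big.

By Proposition \ref{relation} and Lemmas \ref{keel} and \ref{slope}, $L$ is semiample. In particular $\cL$ is nef on the generic fiber, so $c>0$ unless $d=0$. Thus $\cL$ is ample on the generic fiber, and \cite[Theorem 1.2]{Wi} finishes the proof.
\end{proof}

\section{The integral models}

By Theorem \ref{semiample} the ring $\bigoplus_mH^0(\cY,\cL^m)$ is finitely generated. As $\cY$ is normal, it is the ring of sections of norm at most $1$ on the generic fiber. Taking Galois invariants and descending to $E$, we see that
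\[
S^*_K:=\operatorname{Proj}\bigoplus_{m\geq0}\{s\in H^0(\Sh^*_{K,E},\omega^{cm})\mid|s|\leq1\}
\]
is a normal, flat, projective model of $\Sh^*_{K,E}$ over $\cO_E$. The prime-to-$p$ Hecke maps preserve the norm, so they extend to finite maps between these models.

We work over $\cO_{\breve E}$ until the proof of Theorem \ref{main}. The map $\cY\to S^*_K$ is the contraction of $\cL$, followed by the quotient by a finite group. By Theorem \ref{semiample} and Lemma \ref{glue}, the relation $\sim$ descends to the special fiber of $S^*_K$. Its classes there are finite, by Proposition \ref{relation}.

Remove from $S^*_K$ the boundary of the generic fiber, and those points of the special fiber whose Igusa structure lies in the boundary of $\Igs'^*$. By Proposition \ref{affine} this set is closed. Let $S_K$ be its complement. The Hecke maps restrict to finite maps between the $S_K$. Set
\[
\cS:=\Igs\times_{\Bun_G}\Sht_{\cG,\mu}\ \subseteq\ \cS':=\Igs'\times_{\Bun_{G'}}\Sht_\cG .
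\]
The generic fiber of $\cS$ is $\Sh_K$. Isomorphisms of shtukas form quasi-compact sheaves, cf.\ Lemma \ref{frob} and \cite[\S 3]{DHKZ1}. By Lemma \ref{aut} the automorphism groups of geometric points of $\cS'$ are therefore trivial. So $\cS'$ is a quasi-separated v-sheaf, and $\cS$ is closed in it.

\begin{proposition}\label{iota}
There is a unique map $\iota\colon S_K^\blacklozenge\to\cS$ which extends the inclusion on the generic fiber.
\end{proposition}
\begin{proof}
On the preimage of $S_K^\blacklozenge$ in $\Spd R^+$, the map \eqref{themap} lands in $\cS'$. This preimage is a v-cover of $S_K^\blacklozenge$, and $\cS'$ is quasi-separated. So the map descends if it is constant on geometric fibers. This is clear in characteristic zero. Two geometric points in characteristic $p$ with the same image define two marked shtukas over a valuation ring $C'^+$. They are isomorphic over an extension of $C'$, and hence over the valuation ring by Proposition \ref{separated}. Thus the map descends. As $S_K$ is flat, the generic fiber is dense in $S_K^\blacklozenge$, cf.\ \cite[\S 2]{AGLR}. This gives uniqueness, and shows that $\iota$ lands in $\cS$.
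\end{proof}

For $x\in S_K(k)$ let $\cM_x$ be the formal completion of $\cM^{\mathrm{int}}_{\cG,b_x,\mu}$ at the base point. It is the open subsheaf of those points which specialize to the base point. Its generic fiber is dense and connected, cf.\ \cite[\S 3.4]{PR}, \cite{Gl}, \cite{AGLR}, \cite{GL2}. The Igusa structure of $\iota(x)$ defines a map $\cM^{\mathrm{int}}_{\cG,b_x,\mu}\to\cS$. Write $\widehat S_x=\Spd\widehat\cO_{S_K,x}$.

\begin{proposition}\label{completions}
The maps $\cM_x\to\cS$ and $\widehat S_x\to\cS$ are injective and have the same image.
\end{proposition}
\begin{proof}
Two geometric points of $\cM_x$ with the same image differ by an automorphism $\gamma$ of $\cE_{b_x}$ which preserves the Igusa structure. Its specialization is an automorphism of $\iota(x)$, and so is trivial. Thus $\gamma$ lies in the unipotent part of $\mathrm{Aut}(\cE_{b_x})$, and $\gamma^{p^n}$ tends to $1$. By Lemma \ref{aut} we get $\gamma=1$. So $\cM_x\to\cS$ is injective.

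Let $x'\sim x$. We claim that $\widehat S_{x'}\to\cS$ factors through $\cM_x$. A map $\Spa(B,B^+)\to\widehat S_{x'}$ extends to $\Spd B^+$. Consider the perfectoid space $T'=\Spd B^+\times\Spa C^\flat$. The fiber product $T'\times_\cS\cM^{\mathrm{int}}_{\cG,b_x,\mu}$ is the space of isomorphisms between the given map $T'\to\Igs$ and the constant one. By Lemma \ref{open} its open subspace $T'\times_\cS\cM_x$ surjects onto an open of $T'$. This open contains the zero locus of a pseudo-uniformizer $t$ of $B$, on which our map is constant. So it contains $\{|t|\leq|p^\flat|^n\}$ for some $n$. The part of this set where $t\neq0$ covers $\Spa(B,B^+)$, and the claim follows.

Conversely, a point of $S_K^\blacklozenge$ which maps into $\cM_x$ specializes to a point equivalent to $x$. Hence
\[
\coprod_{x'\sim x}\widehat S_{x'}=S_K^\blacklozenge\times_\cS\cM_x\longrightarrow\cM_x
\]
is quasi-compact. It is also partially proper, and thus closed. A point of rank one in the generic fiber of $\cM_x$ is a point of $\Sh_K$ whose marked shtuka specializes to that of $x$. So it specializes in $S^*_K$ to some $x'\sim x$. The map is therefore an isomorphism on generic fibers. By density it is surjective, and by connectedness the class of $x$ is $\{x\}$.

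As this holds for all $x$, the closed relation $\sim$ is trivial on the special fiber of $S_K$. Consider two geometric points $\Spa(C',C'^+)\to S_K^\blacklozenge$ in characteristic $p$ with the same image in $\cS$. By Lemma \ref{frob} and Proposition \ref{affine} their marked shtukas over $\cO_{C'}$ are isomorphic. So the points are equal. Thus $\widehat S_x\to\cM_x$ is quasi-compact, quasi-separated and bijective on geometric points, and hence an isomorphism.
\end{proof}

It remains to prove the extension property. For this we need a lemma on $\ell$-adic monodromy.

\begin{lemma}\label{bounded}
There is a quasi-compact open of $\Sh'_{K'}$ which contains the images of all points of $\varprojlim_{K'^p}\Sh'_{K'}$ with values in complete extensions of $\breve E$ whose value group lies in $\frac1e\Z[1/p]$ for some $e$.
\end{lemma}
\begin{proof}
By \cite[Theorem 6.5]{dJ} some alteration of $\Sh'^{\tor}_{K'}$ has a projective model in which the special fiber and the preimage of the boundary form a strictly semistable pair. Our point lifts to it over a finite extension. Let $m_j\in\Q_{>0}$ be the valuations at this point of local equations for the components through its specialization. The $\ell$-adic tower is tame. Let $N_j$ be the logarithms of its local monodromies along these components. Up to conjugacy only finitely many tuples $(N_j)$ occur.

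The tower splits over our point, and the value group is not $\ell$-divisible. So $\sum m_jN_j=0$ by Abhyankar's lemma. The $m_j$ for vertical components are bounded by the valuation of $p$. No non-trivial combination of the horizontal $N_j$ with coefficients in $\Z_{\geq0}$ vanishes, because it is the logarithm of the monodromy of a punctured disc tending to the boundary. So the $m_j$ lie in a bounded rational polyhedron.
\end{proof}

\begin{proposition}\label{extension}
Let $F_1$ be a complete discretely valued extension of $\breve E$ with algebraically closed residue field. Every $x\in\varprojlim_{K^p}\Sh_K(F_1)$ specializes into $S_K$.
\end{proposition}
\begin{proof}
Let $b$ be the class of the $G'$-bundle $\cE_x$. The isomorphisms $\cE_x\cong\cE_b$ form a torsor over $\Spd F_1$. Its pushout to $J_b(\Q_p)$ is trivial over the completion $F_\infty$ of a $p$-adic Lie extension which contains all $p$-power roots of unity. The field $F_\infty$ is perfectoid, and bundles of positive slope on its Fargues--Fontaine curve have no $H^1$. So the whole torsor is trivial over $F_\infty$. Note that the value group of $F_\infty$ lies in some $\frac1e\Z[1/p]$.

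By Proposition \ref{affine}, $x$ now defines Igusa structures on $\cE_b$ over $\Spd\cO_{F_\infty^\flat}$, compatibly for all $K'^p$. Choose a point of $\cM_{K'}(\cE_b)$ over a finite extension $F_2$ of $\breve E$, with uniformizer $\pi_2$. We obtain a map
\[
\Spd\cO_{F_\infty^\flat}\times\Spd F_2\longrightarrow\varprojlim\nolimits_{K'^p}\Sh'^*_{K'} .
\]
Let $t\in F_\infty^\flat$ be a pseudo-uniformizer. The points $\pi_2=[t^{1/p^n}]$ of the source are untilts of $F_\infty^\flat$. They map to the interior, and hence to the quasi-compact set of Lemma \ref{bounded}. For $n\to\infty$ they converge to the point $t=0$. So this point maps to the interior as well. This says that the specialization of the Igusa structure of $x$ lies in $\Igs'$.
\end{proof}

\begin{theorem}\label{main}
The schemes $S_K$ descend to $\cO_E$ and have the properties stated in Theorem \ref{intro-main}.
\end{theorem}
\begin{proof}
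By Proposition \ref{completions} the prime-to-$p$ Hecke maps induce isomorphisms on the v-sheaves of the completed local rings. These rings are normal and flat, so by \cite[Proposition 18.4.1]{SW} the Hecke maps are \'etale. We have seen that they are finite.

By flatness and Proposition \ref{extension}, the set $S_K(k)$ thus consists exactly of the specializations of those points over finite extensions of $\breve E$ which lift to all levels $K^p$. This description is invariant under $\Gal(C/E)$. So the open subscheme $S_K\subseteq S^*_K$ descends to $\cO_E$. The sheaf $\cS$ descends by Theorem \ref{igusa}, and $\iota$ descends by its uniqueness.

Property a) follows from the properness of $S^*_K$ and Proposition \ref{extension}, after enlarging $R$. For b) we pull back the shtuka on $\cS$ along $\iota$, and glue it to $\cP_K$ along the generic fiber. Property c) is Proposition \ref{completions}.
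\end{proof}

\begin{corollary}\label{cor}
If $\Sh_K$ is proper, then $S_K=S^*_K$ is projective. If $\cG$ is reductive, then $S_K$ is smooth.
\end{corollary}
\begin{proof}
If $\Sh_K$ is proper, then $\Igs$ is closed in $\Igs'^*\times_{\Bun_{G'}}\Bun_{G,\mu}$. So the specialization of each $C$-point stays in $\Igs$, and nothing is removed from $S^*_K$. If $\cG$ is reductive, then $\cM_x$ is the v-sheaf of a power series ring over $\cO_{\breve E}$ by \cite{It}. We conclude by Proposition \ref{completions} and \cite[Proposition 18.4.1]{SW}.
\end{proof}

\end{document}
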